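\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\PSL}{\mathrm{PSL}(2,\mathbb C)}
\newcommand{\SL}{\mathrm{SL}(2,\mathbb C)}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The oriented graph of multi-graftings for arbitrary holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the oriented graph of multi-graftings of $\CP$-structures on a closed surface is connected for every holonomy representation, and that any two of its vertices have a common descendant. This solves the grafting problem of Gallo, Kapovich and Marden.
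\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq2$ with fundamental group $\Gamma_g$, and let $\rho:\Gamma_g\to\PSL$ be a representation. A marked $\CP$-structure with holonomy $\rho$ is an orientation preserving, $\rho$-equivariant local diffeomorphism $D:\widetilde S\to\CP$, taken up to equivariant diffeomorphisms of the universal cover. We write $\mathcal P(\rho)$ for the set of these structures. It is non-empty exactly when $\rho$ is non-elementary and lifts to $\SL$ \cite{GKM}.

A simple closed curve is \emph{graftable} if its holonomy is loxodromic and its lifts develop injectively. The complement in $\CP$ of the closure of a developed lift then covers an annulus, and inserting this annulus along the curve gives another element of $\mathcal P(\rho)$. Doing so along finitely many disjoint curves is a \emph{multi-grafting}. The oriented graph $MG(\rho)$ has vertex set $\mathcal P(\rho)$ and an edge from each structure to each of its multi-graftings.

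When $\rho$ is Fuchsian, Goldman \cite{Go} showed that every structure is a multi-grafting of the uniformizing one, and Ito \cite{It} that any two have a common multi-grafting. Calsamiglia, Deroin and Francaviglia \cite{CDF} proved that any exotic structure is reached from any other in two steps. Schottky holonomy was studied by Baba \cite{Ba12} and Thompson \cite{Th}. Gallo, Kapovich and Marden asked whether $MG(\rho)$ is connected for \emph{every} $\rho$ \cite[Problem 12.1.2]{GKM}. Baba \cite{Ba15,Ba17} proved this \emph{grafting conjecture} when $\rho(\gamma)$ is loxodromic for all $\gamma\neq1$. That hypothesis is generic, but it excludes every representation that has a kernel or whose image contains an elliptic or parabolic element. Our purpose is to remove it.

\begin{theorem}\label{t:main}
Let $\rho$ be any representation and $\sigma_1,\sigma_2\in\mathcal P(\rho)$. Some structure is obtained both from $\sigma_1$ by a finite sequence of multi-graftings and from $\sigma_2$ by a single multi-grafting. In particular $MG(\rho)$ is connected.
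\end{theorem}

Thus any two vertices are joined by a path in which only the last edge is followed backwards. Unlike in \cite{CDF}, this edge cannot be dispensed with. Indeed a grafted structure has a surjective developing map, while a Schottky representation can be the holonomy of infinitely many structures whose developing map is not surjective \cite{Th}. The proof gives no bound on the length of the path, and we do not know whether $MG(\rho)$ always has finite diameter.

As in Baba's work, we move from one finite lamination to another, and we start from his admissible train tracks. The difficulty is that the laminations met on the way may be degenerate for $\rho$. In Section~\ref{s:handles} we attach a class of laminations to a system of handles with non-elementary holonomy; such handles are also the starting point of \cite{GKM}. In Section~\ref{s:generic} we show that a small set of degenerate markings cannot disconnect the mapping class group, provided one may jump inside subsurfaces of complexity one. This is a Lefschetz argument on finite covers of moduli spaces, in the spirit of Nori \cite{No}. Section~\ref{s:conn} shows that the jumps preserve the class.

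\section{Graftable curves and train tracks}

From now on $\mathcal P(\rho)\neq\emptyset$. We fix a lift of $\rho$ to $\SL$ and write $\tr\gamma$ for $\tr\rho(\gamma)$. A group is \emph{elementary} if it fixes a point of $\mathbb H^3$ or preserves a set of one or two points of $\CP$. A \emph{curve} is an essential simple closed curve.

\subsection{Admissible train tracks}\label{ss:tracks}
We view a train track $\tau$ as a union of rectangles glued along their vertical sides. It is \emph{admissible} in a structure $\sigma$ if each lifted rectangle develops into a closed round annulus as follows: the vertical sides go into the two boundary circles, and each horizontal side goes to an embedded arc meeting these circles only at its ends, transversally. Such a rectangle embeds in the universal cover of its annulus, since its boundary has winding numbers $0$ and $1$ only.

Along a train path in $\widetilde S$ the annuli are nested, and there are finitely many up to M\"obius maps. So a bi-infinite path determines two distinct points of $\CP$. A closed path has loxodromic holonomy, with translation length at least proportional to the number of rectangles it crosses.

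Finitely many disjoint train paths can always be drawn so that each develops injectively. In each rectangle, let them run close to a horizontal side, except in thin collars of the vertical sides, where they slide into position while crossing each parallel circle once. Hence multi-curves carried by $\tau$ are graftable. Grafting inserts in each rectangle one slit annulus per strand. The result depends only on the weights, and $\tau$ remains admissible, with wider rectangles.

\begin{lemma}\label{l:baba}
For every $\sigma$ there are an admissible track $\tau$ and a non-empty open set $\mathcal U\subset\mathcal{PML}(S)$ such that $\tau$ carries every maximal geodesic lamination containing a curve of $\mathcal U$.
\end{lemma}

\begin{proof}
Let $L$ be the measured lamination in the Thurston coordinates of $\sigma$. Baba proves that every geodesic lamination $\nu$ containing the support of $L$ is carried by an admissible track \cite[\S1.3.1]{Ba15}. Take for $\nu$ a Hausdorff limit of measured laminations with maximal support tending to $L$. Being carried is an open condition, so $\tau$ carries one of them, say $L'$. If curves $\alpha_n$ tend to $L'$ in $\mathcal{PML}$, then any maximal laminations containing them tend to the support of $L'$. So a small neighborhood of $L'$ will do.
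\end{proof}

In particular curves of $\mathcal U$, and curves disjoint from them, are loxodromic, and $|\tr|\to\infty$ along any sequence of distinct curves of $\mathcal U$.

\subsection{Spirals and their models}
A \emph{spiral} $\lambda=(A,\Delta)$ is the maximal lamination formed by a multi-curve $A$ with connected complement and an ideal triangulation $\Delta$ of $S\setminus A$ whose arcs spiral to the left. We choose the sign of the Dehn twist $T_\alpha$ so that $T_\alpha^n$ produces this spiralling as $n\to+\infty$. The spiral is \emph{balanced} if the arcs admit positive integer weights having the same total at the two punctures coming from each component of $A$.

Suppose that the components of $A$ are loxodromic. Each lifted puncture has a \emph{color} in $\CP$: the attracting fixed point of its closed leaf, oriented in the direction of spiralling. The two sides of a lifted leaf receive its two fixed points. We call $\lambda$ \emph{good} if moreover it is balanced and the two ends of each lifted arc have different colors. A balanced spiral carried by an admissible track is good.

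Let $\lambda$ be good. Replace each lifted triangle by the round disc whose boundary passes through its three colors in positive order. If an arc $e$ has colors $0,\infty$, join the two adjacent discs by a \emph{lune} $\{0\leq\Im w\leq\theta_e\}$ with $D=e^w$. The angle $\theta_e>0$ is prescribed modulo $2\pi$. This gives a structure $\Sigma(\theta)$ on $S\setminus A$.

At a puncture of color $0$, the discs and lunes form stacked half-strips in the coordinate $w=\log D$. The peripheral group acts by a translation $\ell$, where $\Re\ell\neq0$ and $\Im\ell>0$ is the total angle. So the end is a half-plane modulo $\ell$.

Suppose that the two punctures of each component of $A$ have the same total angle. In a common coordinate $w$, the two ends are then opposite half-planes modulo the same $\ell$. After translating one by a large multiple of $2\pi i$ they overlap in a strip, and we glue them along it. The resulting elements of $\mathcal P(\rho)$ are the \emph{models} of $\lambda$, and the overlaps are their \emph{necks}. A further translation by $2\pi i$ lengthens the neck and amounts to grafting along its core.

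\begin{lemma}\label{l:exist}
Every good spiral has a model.
\end{lemma}

\begin{proof}
For any $\theta$, the two total angles at $\alpha\subset A$ differ by $2\pi k_\alpha$ with $k_\alpha\in\Z$. Adding $2\pi$ to $\theta_e$ adds to $k$ the vector $v_e$ counting the ends of $e$ with signs. The sides of a triangle give $v_e+v_{e'}-v_{e''}=\pm2\delta_\alpha$, and $S\setminus A$ is connected, so the $v_e$ generate all vectors with even sum. Balanced weights allow us to keep $\theta$ positive. It remains to see that $\sum k_\alpha$ is even.

The gluing of discs and lunes makes sense for arbitrary shears and positive angles, with varying holonomy. Lift this holonomy of $S\setminus A$ to $\SL$. Let $\mu_p^{-1}$ be the eigenvalue of the peripheral element at $p$ on the line given by its color, so that $\mu_p^2=e^{\ell_p}$. The sign $\prod_p\mu_pe^{-\ell_p/2}$ does not depend on the lift, because the punctures sum to zero in homology. It is therefore continuous in the parameters, hence constant. When the lift extends to $S$, the two punctures of $\alpha$ have the same $\mu_p$, and the sign is $(-1)^{\sum k_\alpha}$. For Fuchsian holonomy we can take all $\theta_e=\pi$. Each total angle is then $2\pi$ times the valence, so $\sum k_\alpha$ is even.
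\end{proof}

\subsection{Common graftings}
The next lemma is a case of Nevanlinna's classification of surfaces with finitely many logarithmic branch points \cite{Ne}.

\begin{lemma}\label{l:triangle}
Let $T$ be a projective ideal triangle whose sides develop injectively onto circular arcs joining three distinct points. Assume that near each vertex, in the logarithmic coordinate, $T$ is the region between two asymptotically horizontal curves. After attaching sufficiently wide lunes to its sides, $T$ becomes a round disc through the three points with three lunes attached.
\end{lemma}

\begin{proof}
Attach lunes of infinite angle. The resulting plane covers the complement of the three points, with exactly three logarithmic branch points and no other branching. Pull back the two discs bounded by the circle through the three points. Each corner of a tile is either ideal or an ordinary point, where exactly two tiles meet. A tile with an ordinary corner forms a slit sphere with its neighbor, and it has no second ordinary corner, since the surface is not a sphere. So the plane is a union of slit spheres and of tiles with three ideal corners.

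The dual graph is a planar tree with valences $2$ and $3$, and its complementary regions are the logarithmic branch points. Hence it is a tripod. Its legs are infinite lunes, which agree far out with those we attached.
\end{proof}

\begin{prop}\label{p:common}
Let a good spiral $\lambda$ be carried by tracks $\tau,\tau'$, admissible in $\sigma,\sigma'$ respectively. Then $\tau$ and $\tau'$ carry multi-curves whose graftings are one and the same model of $\lambda$.
\end{prop}

\begin{proof}
Draw in $\tau$ the closed leaves and long compact pieces of the other leaves, as in \S\ref{ss:tracks}. For each closed leaf $\alpha$ choose a vertical side $t$ that it crosses. On each side of $\alpha$ take consecutive intersection points $p_1,\dots,p_{k+1}$ of $t$ with the spiralling leaves, where $k$ is the valence of the puncture. The segment $[p_1,p_{k+1}]$ and the piece of leaf from $p_1$ to $p_{k+1}$ form a closed \emph{staircase}. The two staircases bound an annulus around $\alpha$.

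Given balanced weights $m_e$ and integers $m_\alpha\geq0$, take $m_e$ copies of the part of $e$ outside these annuli. Join their ends across the annuli by following $\alpha$, with $m_\alpha$ additional turns. Let $\sigma_m$ be the grafting along this multi-curve.

In $\sigma_m$ the lifted annulus around $\alpha$ is a chain of rectangles developing in nested round annuli. So $\log D$ embeds it in $\C$, between two staircases invariant under a translation $\ell$. This translation grows by $2\pi i$ with each crossing strand, and increasing $m_\alpha$ by one moves the staircases apart by $2\pi i$. Remove the annuli, and attach to each staircase the entire half of $\C/\ell\Z$ lying on the side of the annulus. Call the result $\Sigma_m$; it does not depend on the $m_\alpha$.

The piece of $e$ has become a rectangle winding $m_e$ times around a round annulus that separates the colors of $e$. Fix large weights $m^0$. A circular arc joining these colors lifts to the middle of the rectangle. It crosses each boundary circle once, and beyond that circle $\Im\log D$ varies by a bounded amount along it. So its lift continues to the punctures without meeting the staircases again, or the other such arcs. These arcs cut $\Sigma_{m^0}$ into triangles as in Lemma~\ref{l:triangle}. For $m\geq m^0$, one gets $\Sigma_m$ by inserting along them lunes of angles $2\pi(m_e-m_e^0)$. Therefore $\Sigma_m=\Sigma(\theta^0+2\pi m)$ for all large $m$, with $\theta^0$ fixed. If also the $m_\alpha$ are large, $\sigma_m$ is a model.

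The same holds for $\sigma'$, with some $\theta'^0$. The vector $(\theta^0-\theta'^0)/2\pi$ is integral and has equal totals at paired punctures. So we can choose the weights to make the angles agree, and then the $m_\alpha$ to make the necks agree.
\end{proof}

\subsection{Equivalent spirals}
By a \emph{flip} we mean a change of diagonal in one quadrilateral, or in several quadrilaterals with disjoint interiors.

\begin{lemma}\label{l:carry}
Let $\lambda,\lambda'$ be good spirals, equal or related by a flip. Every model of $\lambda$ with long enough necks has an admissible track carrying $\lambda'$.
\end{lemma}

\begin{proof}
We first draw the arcs of $\lambda'$ disjointly in $\Sigma(\theta)$, so that each develops onto the interior of a smooth embedded compact arc. For an arc of $\lambda$, use the middle of its lune. For a new diagonal, note that the two discs and the lune of the quadrilateral form a strip $0<\Im w<h$. The ends $w_0,w_1$ of the diagonal lie on its two boundary lines, and $e^{w_0}\neq e^{w_1}$. There is a graph $\Re w=\kappa\Im w+f(\Im w)$ through $w_0$ and $w_1$, with $\kappa\neq0$ and $f$ smooth and $2\pi$-periodic. (If $h\in2\pi\Z$, then $\Re w_0\neq\Re w_1$.) The exponential is injective on this graph.

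Deep in a neck, these arcs are graphs over $\Re w$ in the coordinate of the neck. Bend them, keeping them graphs, so that they merge with the straight core $\alpha$ at one switch, heading towards their colors. Use lines $\Re w=\mathrm{const}$ as the circles at the switches. If the necks are long, these circles are small around the colors, and each branch develops to an embedded arc between two of them. A thin neighborhood is the required track.
\end{proof}

Call two good spirals \emph{equivalent} if every model of either can be turned into a model of the other by a sequence of multi-graftings.

\begin{prop}\label{p:equiv}
Good spirals related by a flip are equivalent. If balanced spirals $\lambda_n$ converge in the Hausdorff topology to a good spiral $\lambda$, then $\lambda_n$ is good and equivalent to $\lambda$ for large $n$.
\end{prop}

\begin{proof}
The first claim follows from Lemma~\ref{l:carry} and Proposition~\ref{p:common}. For the second, Lemmas~\ref{l:exist} and~\ref{l:carry} give a structure $\sigma_0$ with an admissible track $\tau$ carrying $\lambda$, hence $\lambda_n$ for large $n$. A model of one of these two spirals, once its necks are lengthened, has a common grafting with $\sigma_0$ in which $\tau$ is still admissible. A further grafting gives a model of the other.
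\end{proof}

\section{Construction of a class from a system of handles}\label{s:handles}

\subsection{Directions in a handle}
A \emph{handle} is a one-holed torus $H\subset S$. Suppose that its holonomy is non-elementary, and let $c=\partial H$. A \emph{direction} is a loxodromic curve $\alpha\subset H$ with $\tr^2\alpha\neq2+\tr c$. Directions exist, because the traces of the curves of $H$ are unbounded unless the character is dihedral or unitary \cite[Theorem 1.2]{TWZ}.

Let $a,b$ generate $\pi_1H$, with $a$ representing $\alpha$ and $\rho(a)$ diagonal. The inequality says that the diagonal entries of $\rho(b)$ are non-zero. So the arc $e\subset H$ joining the two sides of $\alpha$ has ends of different colors. Cutting $S$ along $\alpha$ and $e$ leaves a surface $F$, which we identify with $S\setminus H$, with two boundary vertices $x,y$. Each triangulation $\Delta$ of $F$ with these vertices gives a spiral $\lambda(\alpha,\Delta)$. It is balanced exactly when $\Delta$ has a loop at $x$ and a loop at $y$.

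Let $r\in\SL$ be the half-turn that conjugates $\rho(a),\rho(b)$ to their inverses, and put $R=\rho(ab)r$. Then $R^2=-\rho([a,b])$, so $\tr^2R=2-\tr c$, and $R$ has order greater than $2$ in $\PSL$. The map $R$ is the holonomy of the lift of the elliptic involution of $H$ that shifts a lift of $c$ by half a period. Hence the successive vertices along this lift have colors $R^j\xi$ for some $\xi\in\CP$.

Give these vertices the \emph{formal colors} $R^j\in\PSL$, and extend equivariantly to $\widetilde F$. The true color of a vertex is its formal color applied to $\xi$. An oriented arc from formal color $u$ to formal color $v$ has \emph{label} $u^{-1}v$. An arc is \emph{proper} if its label is not $1$, and a triangulation is proper if all its arcs are. Two triangulations are \emph{linked} if they are joined by flips through proper balanced triangulations.

\begin{lemma}\label{l:perturb}
For every direction $\alpha$ there are $\phi_n\in\Mod(H)$ such that, for every $\Delta$, the spirals $\lambda(\phi_n\alpha,\Delta):=\phi_n\lambda(\alpha,\Delta)$ converge to $\lambda(\alpha,\Delta)$. For large $n$ the curves $\phi_n\alpha$ are directions, and their colors $\xi_n$ are pairwise distinct. Consequently:
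\begin{enumerate}
\item if $\Delta$ is proper and balanced, $\lambda(\phi_n\alpha,\Delta)$ is good for large $n$;
\item if $\Delta,\Delta'$ are linked and $\lambda(\alpha,\Delta)$, $\lambda(\alpha,\Delta')$ are good, they are equivalent.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\psi\in\Mod(H)$ with $\psi\alpha$ crossing $\alpha$ once. Cut $\psi\lambda(\alpha,\Delta)$ along $\alpha$. The leaves entering $H$ at $x$ and at $y$ first hit opposite sides of $\alpha$, and all later pieces inside $H$ are parallel to $e$. So we obtain $e$ and the arcs of $\Delta$, up to a power of the half-twist about $c$ that does not depend on $\Delta$. Correct $\psi$ by this power and put $\phi_n=T_\alpha^n\psi$. The convergence follows.

The point $\xi_n$ is fixed by $\rho(a^nb)$, for a suitable generating pair $(a,b)$ as above. These elements have traces tending to infinity. No two of them share a fixed point, since $H$ is non-elementary. As a non-trivial label has at most two fixed points, (1) follows. For (2), apply (1) to the finitely many linking triangulations and use Proposition~\ref{p:equiv}.
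\end{proof}

\subsection{Genus two}\label{ss:two}
If $g=2$, the hyperelliptic involution fixes every unoriented curve, and so fixes the character of $\rho$. Hence $\rho$ extends to the fundamental group of the quotient orbifold. The six standard generators go to elements $r_1,\dots,r_6\in\PSL$ with product $1$. Each $r_i$ conjugates the lifts to $\SL$ of the $r_ir_j$ to their inverses, and these are not all $\pm1$. So the $r_i$ are half-turns.

\begin{lemma}\label{l:two}
If $g=2$ and $H$, $F$ are non-elementary, all balanced triangulations of $F$ are proper and linked.
\end{lemma}

\begin{proof}
Simple loops of $F$ have non-trivial holonomy. An arc from $x$ to $y$ is reversed by the hyperelliptic involution, so its label is conjugate to some $r_i$. Thus all arcs are proper.

In the twice punctured torus $S\setminus\alpha$, disjoint loops at the two punctures are parallel and cut out two annuli. So a balanced triangulation consists of two such loops and four arcs joining the punctures. The four arcs cut out two quadrilaterals, and the two balanced choices of diagonals differ by a flip. In the quotient, the four arcs join the puncture to four cone points, and one of them is $e$. The braid group on the other three acts transitively on such systems. Each of its standard generators is realized, for one of the two choices of diagonals, by a flip in an annulus.
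\end{proof}

\subsection{Higher genus}
In this subsection $g\geq3$, the holonomy of $F$ is non-elementary, and colors are formal colors. The first lemma is due to Gravier and Payan \cite{GP} in the case of exactly four colors.

\begin{lemma}\label{l:polygon}
A polygon with proper sides and at least three colors has a proper triangulation. With at least four colors, any two are joined by flips through proper triangulations.
\end{lemma}

\begin{proof}
If some color occurs at a single vertex, the fan at this vertex is proper, and any proper triangulation can be flipped to it. Otherwise we use induction. Call a vertex removable if its neighbors have different colors. There is one, and cutting it off loses no color. This proves existence.

With four colors there are now at least eight vertices. By induction, the proper triangulations with an ear at a given removable vertex are connected. Any two non-adjacent removable vertices are ears of a common proper triangulation. Finally, every triangulation has two non-adjacent ears, so any two triangulations have ears that are equal or non-adjacent.
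\end{proof}

\begin{lemma}\label{l:four}
A polygon obtained by cutting $F$ along proper arcs has at least four colors.
\end{lemma}

\begin{proof}
Going around the polygon, we read the label $R$ twice, and two inverse labels for each arc. The labels generate a non-elementary group. If there were at most three colors, the boundary would be a closed walk on a triangle with labels $u_1,u_2,u_3$, where $u_1u_2u_3=1$. The group is neither cyclic nor dihedral, so the sets $\{u_i^{\pm1}\}$ are disjoint and at most one $u_i$ is an involution. The walk crosses the three edges the same algebraic number of times. This number is $\pm2$ for the edge labelled $R^{\pm1}$, and $0$ for any other edge whose label is not an involution. This is a contradiction.
\end{proof}

\begin{lemma}\label{l:annulus}
Let $E$ be a system of proper arcs, with a loop at each vertex, that cuts $F$ into an annulus. All proper triangulations containing $E$ are linked.
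\end{lemma}

\begin{proof}
Let $u_i,v_j$ be the lifted vertices on the two sides of the annulus, with periods $m,n$. Write $(i,j)$ for the arc $u_iv_j$. Every triangulation contains such an arc, and by the last two lemmas those containing a given proper one are linked. No two improper sites of $\Z^2$ are adjacent. So the proper sites are connected by horizontal, vertical and diagonal steps.

Let $e,e'$ be proper arcs one step apart. For a horizontal or vertical step, they cut off a triangle, and the rest has at least three colors. So they lie in a common proper triangulation.

For a diagonal step we may assume that the other two corners of the unit square are improper. Then $u_i,u_{i+1},v_j,v_{j+1}$ carry just two colors. By Lemma~\ref{l:four}, a third color occurs among $u_{i+2},\dots,u_{i+m},v_{j+2},\dots,v_{j+n}$. Say it occurs on the first side, and first at $u_k$. The arc $e''=(k,j+1)$ is proper and disjoint from $e$. It divides the polygon of $e$ into a part with exactly three colors and a part containing a fourth. So $e,e''$ lie in a common proper triangulation, and likewise $e',e''$.
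\end{proof}

Let $d_1,\dots,d_{g-1}$ be disjoint curves cutting $F$ into a planar surface, with $\tr^2d_i$ pairwise distinct and different from $0$ and $4$. A \emph{lasso} is a loop at $x$ or $y$ that bounds an annulus with some $d_i$. A \emph{lasso system} consists of disjoint lassos, one on each side of each $d_i$, and uses both vertices.

\begin{lemma}\label{l:lasso}
Every lasso system extends to a proper triangulation, and all triangulations obtained in this way are linked.
\end{lemma}

\begin{proof}
A lasso system cuts $F$ into a polygon and $g-1$ annuli. The polygon has at least three colors, since its labels are not all equal up to inversion. The arcs crossing the annulus of $d_i$ form a sequence, in which the improper ones lie in one residue class modulo the order of $\rho(d_i)$. This order exceeds $2$, so two consecutive arcs are proper. This gives the extension.

Suppose that two such triangulations agree on the annuli of the $d_j$ with $j\neq i$ and on one lasso of $d_i$, and that their common lassos use both vertices. Select one common lasso for each curve, still using both vertices, and one common crossing arc for each $j\neq i$. These cut $F$ into an annulus, so Lemma~\ref{l:annulus} links the triangulations. This covers all extensions of one system, by changing the annuli one at a time. It also covers two moves on systems: sliding a lasso over an adjacent one at the same vertex, and sliding a lasso to the other vertex without emptying its own. These moves realize the generators of the braid group of the holes of $F\setminus\bigcup d_i$, so they connect all lasso systems.
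\end{proof}

\subsection{Changing the handle}
A \emph{handle system} consists of disjoint handles $H_1,\dots,H_g$ with boundaries $c_i$, and curves $a_i\subset H_i$. If $g\geq3$ it also includes, for each $i<g$, a curve $s_i$ outside the handles that bounds a pair of pants with $c_i$ and $c_{i+1}$. It is \emph{regular} if all $H_i$ are non-elementary and, when $g\geq3$,
\begin{enumerate}
\item[(R1)] the $\tr^2a_i$ are pairwise distinct and different from $0$ and $4$;
\item[(R2)] $\rho(s_i)\neq\pm1$, and $\tr^2s_i$ differs from $2-\tr c_i$ and from $2-\tr c_{i+1}$.
\end{enumerate}
For a regular system, let $\mathcal T_i$ be the class of linked triangulations of $S\setminus H_i$ given by Lemma~\ref{l:two}, or by Lemma~\ref{l:lasso} for the curves $a_j$ with $j\neq i$.

\begin{prop}\label{p:class}
For a regular handle system, all good spirals $\lambda(\alpha,\Delta)$, with $\alpha$ a direction in some $H_i$ and $\Delta\in\mathcal T_i$, are equivalent.
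\end{prop}

\begin{proof}
By Lemma~\ref{l:perturb} such spirals exist for each $i$, and their class depends only on $\alpha$. So it suffices to compare directions $\alpha_1,\alpha_2$ in two consecutive handles, say $H_1,H_2$. Let $e_i,x_i,y_i$ be their arcs and vertices.

We use the following operation. Given a side $uv$, flip in turn the arcs issuing from $u$, starting next to $uv$, until $u$ is cut off by an ear. Each new arc is an old arc or side with one or both of its ends slid from $u$ to $v$. We call this \emph{sliding $u$ to $v$}.

\emph{Spirals with two closed leaves.} Draw four disjoint arcs $x_1x_2$, $x_2y_1$, $y_1y_2$, $y_2x_1$ in the pair of pants bounded by $c_1,c_2,s_1$ (in the annulus between the handles if $g=2$). Any spiral containing them is balanced. If $g=2$, they complete $\alpha_1,e_1,\alpha_2,e_2$ to a spiral $\lambda^1=\lambda^2$.

If $g\geq3$, add an arc so that the subsurface $O$ beyond $s_1$ lies in a digon with vertices $x_1,x_2$. Enclose $O$ in a loop at $x_1$. Triangulate it by arcs with non-trivial holonomy, including two lassos for each $a_j$ with $j\geq3$. This is possible as in Lemma~\ref{l:lasso}, the polygon now having an odd number of sides. Call this spiral $\lambda^1$. Sliding $x_1$ to $x_2$ inside the digon leads by flips to a similar spiral $\lambda^2$, with $O$ attached at $x_2$.

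Apart from $e_1$ and $e_2$, each arc used is a loop with non-trivial holonomy or joins the two handles. Replace $\alpha_2$, and then $\alpha_1$, by directions given by Lemma~\ref{l:perturb}. This preserves their classes and makes all these spirals good. Hence $\lambda^1$ and $\lambda^2$ are equivalent. By symmetry it remains to show that $\lambda^1$ is in the class of $\alpha_1$.

\emph{Removing the leaf $\alpha_2$.} Widen the arcs $x_1x_2$ and $y_1y_2$ to bands, so that on each side of $\alpha_2$ the corners of all triangles lie in a small interval. Glue the two sides with each interval inside the opposite band, and extend the corners along that band to $y_1$ or to $x_1$. This gives a triangulation $\Delta'$ of $S\setminus H_1$ whose arcs, cut along $\alpha_2$, are those of $\lambda^1$. The arcs $x_2y_1$ and $y_2x_1$ have become loops at $y_1$ and $x_1$, so $\Delta'$ is balanced. The spirals $\lambda(\alpha_1,T_{\alpha_2}^n\Delta')$ converge to $\lambda^1$, so they are equivalent to it for large $n$. We must check that $T_{\alpha_2}^n\Delta'\in\mathcal T_1$. For $g=2$ this is Lemma~\ref{l:two}.

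For $g\geq3$, the complement of $O$ is a copy of $H_2$ with three boundary vertices, one of which is $y_1$. Slide the other two to $y_1$. Loops at $x_1$ and $y_1$ are present throughout. The boundary parallel arcs that occur have labels conjugate to $R^2$, to $\rho(c_2)$, or to a product of $R$ with a conjugate of $\rho(s_1)^{\pm1}$, up to inversion. They are proper by (R2). Every other arc follows a curve $k\subset H_2$ crossing $\alpha_2$. After twisting, its label is $u\rho(T_{\alpha_2}^nk)v$ with $u,v$ independent of $n$. The curves $T_{\alpha_2}^nk$ accumulate on $\alpha_2\cup e_2\subset\lambda^1$, so their traces tend to infinity by \S\ref{ss:tracks} and Lemma~\ref{l:carry}. Thus these arcs too are proper for large $n$.

At the end $H_2$ is enclosed in a loop at $y_1$. All triangulations inside this loop are proper and are connected by flips. One of them contains two lassos of $a_2$, and together with those in $O$ they form a lasso system.
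\end{proof}

We call this equivalence class the \emph{class of the system}. For any $i$, it is determined by $H_i$ and the curves $a_j$ with $j\neq i$. For $g=2$ it is determined by $H_i$ alone.

\section{Generic mapping classes}\label{s:generic}

\subsection{Robust groups}
A subset of a group $G$ is \emph{periodic} if it is a union of cosets of a normal subgroup of finite index, called a \emph{period}. Its \emph{density} is the proportion of these cosets. Let $\mathcal K$ be a finite non-empty family of subgroups. We say that $G$ is \emph{robust} relative to $\mathcal K$ if there is a finite set $X\subset G$ containing $1$ with the following property. For every $\varepsilon>0$ there is $\delta>0$ such that every periodic set $W$ of density $>1-\delta$ contains a periodic set $W'$ of density $>1-\varepsilon$, any two of whose points are joined by a \emph{chain in $W$}. A chain is a sequence of points with each $x_i^{-1}x_{i+1}$ in $XKX$ for some $K\in\mathcal K$.

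If $\varepsilon<1/2$, we can give $W'$ any period $N$ of $W$. Indeed $W'$ meets $nW'$ for each $n\in N$, so it can be replaced by $NW'$. Members of $\mathcal K$ can clearly be enlarged, conjugated, or replaced by subgroups of finite index.

\begin{lemma}\label{l:formal}
\begin{enumerate}
\item Robustness passes to quotients. If a quotient of $G$ is robust, so is $G$, relative to the preimages.
\item Robustness passes to overgroups of finite index. It passes to a subgroup $G_0$ of finite index, relative to finitely many groups $G_0\cap tKt^{-1}$.
\item A product $K_1\times K_2$ is robust relative to its factors.
\item If $G$ is robust relative to $\mathcal K$, and each $K\in\mathcal K$ relative to $\mathcal K_K$, then $G$ is robust relative to $\bigcup\mathcal K_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take preimages and images of $W$; chains project and lift. For (2), let $T$ be a transversal of $G_0$ containing $1$. To go up, use the set $\{x\in G_0:xT\subset W\}$. To go down, use $WT$ and project chains to $G_0$; each non-empty set $G_0\cap tKt'$ is a coset of $G_0\cap tKt^{-1}$. For (3), keep the points of $W$ whose $K_1$-coset lies in $W$ with density $>1/2$. Any two such cosets have points of $W$ with the same first coordinate.

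For (4), let $N$ be a period of $W$. If $\delta$ is small, $W$ has high density in most cosets $xK$. Apply the robustness of $K$ in one such coset from each $N$-orbit, with period $N\cap K$. This gives a periodic set $W_K\subset W$ of high density in which any two points of the same $K$-coset are joined by a chain in $W$. Now apply the robustness of $G$ to the set of $x$ such that $x(X\cup X^{-1})\subset W_K$ for all $K$.
\end{proof}

We use two results from algebraic geometry. First, if $V$ is a smooth irreducible variety and $f:V\to\mathbb P^n$ has image of dimension at least $2$, then the preimage of a general hyperplane is irreducible and its fundamental group maps onto $\pi_1V$ \cite[Theorem 1.1]{FL}. Second, the complement of an affine open set in a smooth projective surface is the support of an effective ample divisor \cite{Gm}.

\begin{lemma}\label{l:lefschetz}
Let $U$ be a smooth connected complex affine surface. Then $\pi_1U$ is robust relative to the centralizers of meridians of the boundary curves of some smooth compactification.
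\end{lemma}

\begin{proof}
Take a compactification with simple normal crossing boundary and blow up all its double points. Let $D_j$ be the resulting boundary curves, and $L=\sum m_jD_j$ an ample divisor with all $m_j>0$. Let $V_j$ be a tubular neighborhood of $D_j$, and $K_j$ the image of $\pi_1(V_j\cap U)$. This group centralizes the meridian of $D_j$.

The components above $V_j\cap U$ in the universal cover correspond to the cosets $xK_j$. Each double point lies on an exceptional curve $D_j$. If $D_i$ meets this curve, then $V_i\cap V_j\cap U$ is connected and carries $\pi_1(V_j\cap U)$. So there is a fixed $x_{ij}$ such that $xK_j$ meets exactly one component above $V_i$, namely $xx_{ij}K_i$, for every choice of $x$ in the coset.

Let $W$ have density $>1-\delta$ and period $N$ of index $d$. Put $W_1=\{x\in W:xx_{ij}\in W\text{ for all }i,j\}$. Extend the cover defined by $N$ to a finite map $\pi$ from a normal projective surface $Y$. The curves $E$ above $D_j$ are disjoint, and correspond to the double cosets $NxK_j$. Let $w(E)$ be the density of the double coset, and $\widehat E$ the part of $\pi^*D_j$ supported on $E$. For all $i$, including $i=j$,
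\[
\widehat E\cdot\pi^*D_i=d\,w(E)\,D_j\cdot D_i,\qquad\text{and}\qquad \widehat E^2=\widehat E\cdot\pi^*D_j.
\]
For a set $P$ of such curves let $L_P$ be the part of $\pi^*L$ supported on $P$. Below, $C$ denotes constants depending only on the compactification and on $L$. The formulas give $|\widehat E\cdot L_P|\leq Cd\,w(E)$ and $L_P\cdot\pi^*L\geq d\,w(P)$.

Let $Q$ be the set of curves whose double coset meets $W_1$. The other curves have total weight at most $C\delta$, so $L_Q^2\geq d(L^2-C\delta)>0$ for small $\delta$. By the Hodge index theorem exactly one connected component $P$ of $Q$ has $L_P^2>0$, and so $L_P^2\geq L_Q^2$. The same theorem gives $L_P\cdot\pi^*L\geq d(L^2-C\delta)$. Hence the curves outside $P$ have total weight at most $C\delta$.

By Riemann--Roch, $L_P$ is big. So there are two algebraically independent functions regular on $Y\setminus P$, defining a map $f$ to $\C^2$. This map is bounded outside the neighborhood $V_P$ of $P$ formed by components of the $\pi^{-1}V_j$. The preimage of a general line far from the origin therefore lies in $V_P$. It follows that the fundamental group of the connected set $V_P\cap\pi^{-1}U$ maps onto $N$, so the preimage of this set in the universal cover is connected.

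Any two cosets belonging to $P$ are thus joined by a sequence of such cosets, each meeting the next. In each consecutive pair the exceptional one contains some $x\in W_1$, and the other contains $xx_{ij}\in W$. So the points $x\in W$ whose coset $xK_1$ belongs to $P$ are joined by chains in $W$. They have density at least $1-C\delta$.
\end{proof}

\begin{prop}\label{p:robust}
The group $\Mod(S)$ is robust relative to finitely many subgroups, each supported on a handle or on a four-holed sphere.
\end{prop}

\begin{proof}
Consider the pure mapping class group $G_{h,n}$ of genus $h$ with $n$ punctures, where $3h-3+n\geq2$. We claim that it is robust relative to stabilizers of non-empty multi-curves. By Lemma~\ref{l:formal}(1) the same then holds with boundary components in place of punctures. Such a stabilizer is, up to finite index, a quotient of the product of the mapping class groups of the pieces. So the proposition follows from Lemma~\ref{l:formal} by induction on the complexity.

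If $h\leq1$, the moduli space $\mathcal M_{h,n}$ is affine. Take a smooth level cover, and in it a general linear section $U$ of dimension $2$. Then $\pi_1U$ maps onto a subgroup of finite index in $G_{h,n}$. The map $U\to\mathcal M_{h,n}$ is proper. So, by stable reduction, a power of each meridian maps to a non-trivial multi-twist, and its centralizer preserves a multi-curve. Lemma~\ref{l:lefschetz} proves the claim for $h\leq1$, and with it the analogue of the proposition in genus zero.

If $h\geq2$, take a simple branched cover of the sphere, of degree $k=2$ if $h=2$ and $k=3$ otherwise. Every mapping class of the closed surface is represented by a lift. For $k=2$ this is classical, and for $k=3$ see \cite{Hi,BE}. Mark on the sphere the branch points and $n+1$ further points, and choose a preimage of each of the latter. The pure classes having a lift that fixes these preimages form a subgroup $G_0$ of finite index. Point-pushing classes are lifts, so $G_0$ maps onto a subgroup of finite index in $G_{h,n+1}$, hence in $G_{h,n}$.

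By the genus zero case, $G_0$ is robust relative to subgroups supported on spheres $Z$ with at most four holes. Their images preserve the preimage of $\partial Z$. The components above $Z$ have genus at most $k-1<h$. So either some curve above $\partial Z$ is essential and non-peripheral, or the subgroup has finite image. This proves the claim.
\end{proof}

\subsection{Generic conditions}
A subset of $\Mod(S)$ is \emph{generic} if it contains periodic sets of density arbitrarily close to $1$. Finite intersections and translates of generic sets are generic.

\begin{lemma}\label{l:padic}
Let $P(\phi)$ be a polynomial with integer coefficients in finitely many traces $\tr\phi\gamma$ and their complex conjugates. If $P$ vanishes identically on no coset of a subgroup of finite index, then $\{P\neq0\}$ is generic.
\end{lemma}

\begin{proof}
The ring generated by the entries of $\rho$ and their conjugates embeds in $\Z_p$ for some odd prime $p$ \cite{Ca}. So $(\rho,\bar\rho)$ is a point of $\mathrm{SL}(2,\Z_p)^{4g}$. The mapping class group $G$ of $S$ minus a disc acts on this space on the right, by isometric word maps. Let $\Omega$ be the closure of $G$ in the profinite group of isometries. The function $P$ extends continuously to $\Omega$. It suffices to show that its zero set $Z$ has Haar measure zero, since the complement then contains clopen sets of measure close to $1$.

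Let $G_1\subset G$ be the kernel of the action modulo $p^2$. On each residue polydisc, rescaled to the unit polydisc, an element $\psi\in G_1$ acts by a power series congruent to the identity modulo $p$. The iterates of such a map are analytic functions of $n\in\Z_p$ \cite[Theorem 1]{Po}. So $n\mapsto P(\omega\psi^n)$ is identically zero or has finitely many zeros. By Poincar\'e recurrence, almost every $\omega\in Z$ satisfies $\omega G_1\subset Z$. If $Z$ had positive measure, it would therefore contain a coset of $G_1$, being closed.
\end{proof}

Fix an open set $\mathcal U$ as in Lemma~\ref{l:baba}. Some pseudo-Anosov class has its attracting lamination in $\mathcal U$. Using its powers, we see that
\begin{equation}\label{e:coset}
\parbox{0.85\textwidth}{every coset of a subgroup of finite index contains a class that maps a given finite set of curves into $\mathcal U$.}
\end{equation}

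\begin{lemma}\label{l:indep}
Let $\gamma_1,\dots,\gamma_k$ be disjoint non-isotopic curves and $P$ a non-zero integer polynomial. Then $P(\tr\phi\gamma_1,\dots,\tr\phi\gamma_k)\neq0$ generically.
\end{lemma}

\begin{proof}
Choose curves $\delta_i$ crossing $\gamma_i$ and no other $\gamma_j$. In a given coset, consider the non-empty set of $\phi$ with all $\phi\delta_i\in\mathcal U$. With $\phi$, it contains $\phi T_{\delta_i}^n$ for all large $n$ in an arithmetic progression. Along this progression the $i$-th trace tends to infinity and the others are constant. By induction on the number of variables, $P$ does not vanish on this set. Apply Lemma~\ref{l:padic}.
\end{proof}

Call a loop \emph{free} if its eigenvalue $\mu$ is not a root of unity and if, in case $\rho$ preserves no round circle, $|\mu|\neq1$ and $\mu/\bar\mu$ is not a root of unity. The numbers $\mu$ and $\mu/\bar\mu$ have degree at most $4$ over a fixed finitely generated field. So there is an $M$ such that those that are roots of unity have order dividing $M$. Thus $\gamma$ is free exactly when $\tr(\gamma^M)\neq2$, if $\rho$ preserves a circle, and exactly when $\tr(\gamma^M)\notin\mathbb R$ otherwise. We note two facts.
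\begin{enumerate}
\item[(F1)] A handle containing a free curve is non-elementary unless its holonomy preserves a set of one or two points of $\CP$. Indeed, in the second case a free curve is loxodromic. In the first, a subgroup fixing a point of $\mathbb H^3$ preserves the perpendicular through that point to the invariant plane.
\item[(F2)] Let $\mu$ be the eigenvalue of a free loop. If $\tr\gamma_k$ is a non-constant Laurent polynomial in $\mu^k$, then $\gamma_k$ is free for all but finitely many $k$. This is clear in the first case. In the second, apply the Skolem--Mahler--Lech theorem to the imaginary part of $\tr(\gamma_k^M)$.
\end{enumerate}

\begin{lemma}\label{l:free}
If $\gamma$ is a non-separating curve, $\phi\gamma$ is generically free.
\end{lemma}

\begin{proof}
If $\rho$ preserves a circle, use Lemma~\ref{l:indep}. By Lemma~\ref{l:padic}, it remains to prove that $\rho$ preserves a circle whenever $\tr(\gamma^M)$ is real on an entire orbit of a normal subgroup of finite index.

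Let $\alpha\in\mathcal U$ be non-separating, with eigenvalue $|\mu|>1$, and let $\gamma$ be a curve of the orbit crossing it. The trace of $T_\alpha^n\gamma$ is an unbounded Laurent polynomial in $\mu^n$, so its larger eigenvalue is asymptotic to $C\mu^{kn}$ with $k\geq1$. The $M$-th power of this eigenvalue is real for $n$ in a progression. Hence $\mu/\bar\mu$ is a root of unity, and $\mu^M$ is real.

Diagonalize $\rho(\alpha)$, and let $\beta$ cross $\alpha$ once, with holonomy $\left(\begin{smallmatrix}p&q\\r&s\end{smallmatrix}\right)$. The traces of $\alpha^n\beta$ tend to infinity as $n\to\pm\infty$, and the commutator is loxodromic, so $pqrs\neq0$. For large $n$ the curve $\alpha^n\beta$ lies in $\mathcal U$, and has eigenvalue
\[
\mu_n=p\mu^n\bigl(1+(qr/p^2+o(1))\mu^{-2n}\bigr).
\]
As $\mu_n^M$ and $\mu^M$ are real, the factor in brackets is eventually real. So $\mu^2$ is real. Now let $\gamma$ be any non-separating curve, and choose $\alpha$ crossing it. Then $\tr^2T_\alpha^n\gamma$ is a Laurent polynomial in $\mu^{2n}$ that is real for large $n$, hence for $n=0$. So every non-separating curve has real or imaginary trace.

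Take generators $x_1,\dots,x_{2g}$ of $\Gamma_g$ given by a $4g$-gon with opposite sides identified, oriented so that for $i<j<k$ the loops $x_ix_j^{\pm1}$ are simple, and $x_ix_j^{-1}x_k$, $x_kx_j^{-1}x_i$ bound a two-holed torus. All these curves are non-separating. By Lemma~\ref{l:indep} we may assume that $\tr x_i\neq0$ and that the two boundary traces always have non-zero sum. If a sum of two numbers, each real or imaginary, is non-zero and of one of these types, then both are of that type. Apply this to the identities
\begin{gather*}
\tr AB+\tr AB^{-1}=\tr A\tr B,\\
\tr ABC+\tr CBA=\tr A\tr BC+\tr B\tr AC+\tr C\tr AB-\tr A\tr B\tr C.
\end{gather*}
We find a sign character $\chi$ such that $\bar\rho$ and $\chi\rho$ have the same traces on all these loops. They then have the same character and are conjugate. So $\rho$ commutes with an antiholomorphic M\"obius map. As $\rho$ is non-elementary, this map is an involution without an isolated fixed point in $\mathbb H^3$, that is, a reflection in a circle.
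\end{proof}

\section{Connectedness}\label{s:conn}

Fix a handle system. For generic $\phi\in\Mod(S)$, the curves $\phi a_i$ are free and
\begin{equation}\label{e:pants}
\tr\phi c_i\neq2,\qquad\tr\phi c_i\neq\tr^2\phi a_i-2.
\end{equation}
These inequalities say that the pair of pants $\phi(H_i\setminus a_i)$ has irreducible holonomy. So $\phi H_i$ is non-elementary by (F1). By Lemma~\ref{l:indep}, the image of the system under $\phi$ is then generically regular. When it is regular, let $\Phi(\phi)$ be its class.

We say that $\Phi$ is \emph{generically invariant} under $K\subset\Mod(S)$ if there is a generic set on which $\Phi(\phi)=\Phi(\phi')$ whenever $\phi^{-1}\phi'\in K$. By intersecting translates, we see that this property passes from generators to any single element. Once it holds for all single elements, it passes from $K$ to every $xKy$, and from a subgroup to its overgroups of finite index.

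\begin{prop}\label{p:invariant}
The function $\Phi$ is generically invariant under every single mapping class, and under $\Mod(Z)$ for every handle or four-holed sphere $Z\subset S$.
\end{prop}

\subsection{Proof for $g\geq3$}
Let $G_i$ be the stabilizer of $H_i$ and of each $a_j$ with $j\neq i$. Wherever it is defined, $\Phi$ is invariant under $G_i$. We may take the Lickorish generators to be twists in a handle, or twists about curves that miss all $a_j$ and meet only two handles. So the $G_i$ generate $\Mod(S)$, and the first claim follows.

If $Z$ is a handle, $\Mod(Z)$ is conjugate into $G_1$. The same holds if $Z$ is a four-holed sphere disjoint from a handle $H$. Indeed, cut the rest of $S$ into pairs of pants; some of the cutting curves and of the components of $\partial Z$ then cut $S\setminus H$ into a planar surface.

The only remaining case is $g=3$, with $Z'=S\setminus Z$ another four-holed sphere. We may assume that $\partial Z=a_1\cup a_2\cup a_3\cup f$, and that $H_i$ is a neighborhood of $a_i$ and of a curve crossing $a_i$ and $f$ once each. Here $s_1=c_3$ and $s_2=c_1$. The group $\Mod(Z)$ is generated by the $T_{a_i}$ and by the twists about three curves, each enclosing two of the $a_i$ and missing the third handle. Each of these generators lies in some $G_i$.

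We know that $\Phi$ is generically invariant under $\langle T_f\rangle$, since $f$ lies in a handle. Shrink the corresponding generic set so that, besides the conditions above,
\begin{itemize}
\item $f$ is free;
\item the pair of pants spanned in $Z'$ by $a_i$, $f$ and the arc of $H_i$ is irreducible, for each $i$;
\item the eigenvalue of $f$ is not a product of eigenvalues of $a_1,a_2,a_3$.
\end{itemize}
Here and below we omit the marking from the notation. Replace this set by the union $W$ of its periodic subsets.

Let $\phi\in W$ and $\psi\in\Mod(Z)$. We claim that $\phi\psi T_f^n$ gives a regular system for all large $n$. Diagonalize $\rho(f)$, with eigenvalue $\mu$. The holonomy of $H_i\setminus a_i$ is generated by $u_i$ and $\rho(f)^nv_i\rho(f)^{-n}$, where $u_i$ comes from $Z$, and $v_i$ comes from $Z'$ and has non-zero off-diagonal entries. For large $n$ these two elements have no common fixed point. So $H_i$ is non-elementary, and $\rho(c_i)\neq\pm1$.

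Moreover $\tr c_i$ is a combination of $\mu^{2n},1,\mu^{-2n}$, and it is constant only if $u_i$ is diagonal. By comparing degrees, an identity $\tr^2c_j=2-\tr c_i$ would force both traces to be constant. Two of the $u_i$ would be diagonal, hence also the third, contrary to the last condition. So (R2) holds for large $n$, proving the claim.

Now let $\phi,\phi\psi\in W$, and write $\psi$ as a word in the generators above, with initial subwords $\psi_j$. Choose $n$ large and so divisible that $\phi T_f^n,\phi\psi T_f^n\in W$. All the $\phi\psi_jT_f^n$ give regular systems, and $T_f$ is central in $\Mod(Z)$. Hence
\[
\Phi(\phi)=\Phi(\phi T_f^n)=\Phi(\phi\psi T_f^n)=\Phi(\phi\psi).\qed
\]

\subsection{Proof for $g=2$}
Place the six cone points of \S\ref{ss:two} in cyclic order on a circle. Consecutive pairs and triples give curves $(12),\dots,(61)$ and handles $(123),\dots,(612)$. Our system is $H_1=(123)$, $H_2=(456)$, with curves $a=(23)$ and $d=(56)$. When a handle $(ijk)$ and its complement are non-elementary, write $[ijk]$ for their class.

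A marking gives six half-turns $r_i$. We view them as unit vectors $v_i$, up to sign, in the space $\C^3$ of traceless matrices. Then
\[
\tr r_ir_j=\pm2\,v_i\cdot v_j,\qquad\tr\partial(ijk)=2-4\det(v_i,v_j,v_k)^2.
\]
By (F1), if two vectors of a handle give a free curve, the handle is elementary exactly when the third lies in their plane or is orthogonal to it. The twist $t_i$ about $(i,i+1)$, suitably oriented, replaces $(r_i,r_{i+1})$ by $(r_ir_{i+1}r_i^{-1},r_i)$.

Suppose that $a$ and $d$ are free. Then $t_2^kt_5^l$ rotates $v_2,v_3$ in their plane $\Pi_a$, rotates $v_5,v_6$ in their plane $\Pi_d$, and fixes $v_1,v_4$. A property holds \emph{after twisting} if it holds for all but finitely many $k$ and, given $k$, all but finitely many $l$. We record three facts.
\begin{enumerate}
\item[(a)] By (F2), $(12)$ is free after twisting unless $v_1\perp\Pi_a$, and similarly for $(34),(45),(61)$. The curves $r_2r_6$ and $r_3r_5$ are always free after twisting, as two planes cannot be orthogonal.
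\item[(b)] If $\Pi_a=\Pi_d$, then neither $v_1$ nor $v_4$ lies in this plane or is orthogonal to it. Otherwise five of the $r_i$, hence all six, would preserve a pair of points.
\item[(c)] By (a) and (b), the handles $(612)$ and $(345)$ are non-elementary after twisting.
\end{enumerate}

\begin{lemma}\label{l:edge}
If $a$ and $d$ are free and $(123),(456),(234),(561)$ are non-elementary, then $[123]=[234]$. The same holds with the indices shifted cyclically.
\end{lemma}

\begin{proof}
Suppose first that $a$ is a direction in both $(123)$ and $(234)$. Let $\xi_0$ be one of its colors, and put $\xi_1=r_1\xi_0$, $\xi_2=r_6\xi_1$ and $\xi_3=r_5\xi_2=r_4\xi_0$. These are the colors of a quadrilateral which, with its hyperelliptic image, fills $S\setminus a$. The sides $\xi_0\xi_1$ and $\xi_3\xi_0$ are the arcs $e$ of the two handles, so $\xi_1,\xi_3\neq\xi_0$.

Powers of $t_5$ move $\xi_2$ along an orbit of $\rho(d)$ and fix the other three points. If $\rho(d)$ moves $\xi_1$, this orbit is infinite, and we can make $\xi_2$ different from all three. If it fixes $\xi_1$, then $\xi_3=\xi_1$ and $\xi_2$ is its other fixed point. Then $\xi_2\neq\xi_0$, as otherwise $r_5,r_6,r_1$ would preserve a pair. In both cases the diagonal $\xi_0\xi_2$ and its image complete a good spiral. It belongs to both classes.

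In general, $(12)$ is loxodromic for infinitely many $k$. Its trace is $p\mu^k+s\mu^{-k}$, where $\mu$ is the eigenvalue of $a$ and $(p,s)\neq(0,0)$. This settles the case $|\mu|\neq1$. If $|\mu|=1$ and the claim failed, density of the $\mu^k$ would give $s=\bar p$ and $|p|\leq1$. The handle $(123)$ would then be unitary or reducible. Likewise $(61)$ is loxodromic for infinitely many $l$.

The trace of $(12)$ depends only on $k$ and that of $(61)$ only on $l$, and both are non-constant. The trace of $\partial(612)$ depends non-trivially on each of $k$ and $l$. So we can choose $k,l$ such that $(12)$ is a direction in $(123)$ and $(612)$, the curve $(61)$ is a direction in $(612)$ and $(561)$, the curves $(12),(61),(34),(45)$ are free, and (c) holds. The first case, applied twice, gives $[123]=[612]=[561]=[234]$.
\end{proof}

Consider the generic set of markings that satisfy the hypotheses of Lemma~\ref{l:edge} and $\tr^2a\neq\tr^2d$. On it, $\Phi=[123]=[234]$ is invariant under the stabilizers of $(123)$ and of $(234)$. These generate $\Mod(S)$ and contain a conjugate of the group of any handle.

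Every four-holed sphere is, up to a mapping class, the complement $Z$ of $a\cup d$. Put $\eta=t_1t_2^2t_1$ and $\eta'=t_3t_2^2t_3$. The group $\Lambda=\langle t_2,t_5,\eta,\eta'\rangle$ is commensurable with $\Mod(Z)$, and $t_2,t_5$ are central in it. Let $\phi$ and $\phi\psi$ lie in our set, with $\psi\in\Lambda$. By (a), (c) and Lemma~\ref{l:edge}, we have $[123]=[612]$ after twisting at both markings. So it suffices to show that, for any $\phi'\in\phi\Lambda$, the classes $[612]$ at $\phi'$ and at $\phi'\eta'$ agree after twisting. The argument for $\eta$ is symmetric, and one pair $(k,l)$ serves for all the letters of a word representing $\psi$.

The markings $\phi'$ and $\phi'\eta'$ have the same handles $(234)$ and $(561)$. If these are non-elementary, then (a), (c) and Lemma~\ref{l:edge} give $[612]=[234]$ at both markings after twisting, and we are done.

Suppose that one of them is elementary. Then $\Pi_a\neq\Pi_d$ by (b). With $x=\tr a$ and $y=\tr d$, the number $\det(v_2,v_3,v_4)^2=\det(v_5,v_6,v_1)^2$ is $0$, $1-x^2/4$ or $1-y^2/4$.

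We claim that $v_1$ is not orthogonal to $\Pi_a$, at either marking. Otherwise $r_1$ commutes with $r_2r_3$, and taking the trace of $r_1r_2r_3r_4=(r_5r_6)^{-1}$ gives $y=\pm x\,v_1\cdot v_4$. Then
\[
\det(v_2,v_3,v_4)^2=(1-x^2/4)\,y^2/x^2.
\]
This is none of the three values, because $x^2\neq y^2$ and $a,d$ are free. So $(12)$ is free after twisting at both markings.

Now pass through $\phi_1=\phi't_3$ and $\phi_2=\phi't_3t_2^2$. The pairs $\phi',\phi_1$ and $\phi_2,\phi'\eta'$ each share the handle $(612)$ and the curve $(12)$. The markings $\phi_1,\phi_2$ share the handles $(123),(456)$ and the curve $(45)$. In terms of the vectors of $\phi'$, these two handles are $(v_1,v_2,r_3v_4)$ and $(v_3,v_5,v_6)$, and this curve is $r_3r_5$.

After twisting, the curve is free by (a), and the second handle is non-elementary because $\Pi_a\neq\Pi_d$. The first has the same boundary, so its vectors are independent. It can remain elementary only if $r_3v_4$ stays orthogonal to $v_1$ and $v_2$. This forces $v_4\perp\Pi_a$ and $v_1\in\Pi_a$. Then $r_1r_2r_3r_4$ exchanges the two fixed points of $a$, so $d$ has order two, which is false. Hence Lemma~\ref{l:edge} gives $[612]=[123]$ at $\phi_1$ and at $\phi_2$. This completes the proof of Proposition~\ref{p:invariant}.\qed

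\subsection{Proof of Theorem~\ref{t:main}}
Let $\mathcal K$ and $X$ be given by Proposition~\ref{p:robust}. By Proposition~\ref{p:invariant} there is a generic set on which \eqref{e:pants} holds and $\Phi$ is defined and constant along chains. It contains periodic sets of density arbitrarily close to $1$. So $\Phi$ is constant on a non-empty periodic subset $W'$.

Let $\tau_i$ and $\mathcal U_i$ be given by Lemma~\ref{l:baba} for $\sigma_i$. By \eqref{e:coset} there is $\phi_i\in W'$ with $\phi_ia_1\in\mathcal U_i$. This curve is a direction in $\phi_iH_1$. Complete it to a spiral $\lambda_i$, using a triangulation in the class $\mathcal T_1$ of the system given by $\phi_i$. Then $\lambda_i$ is balanced and carried by $\tau_i$. So it is good and lies in the class $\Phi(\phi_i)$, and therefore $\lambda_1$ and $\lambda_2$ are equivalent.

By Proposition~\ref{p:common}, a multi-grafting of $\sigma_1$ is a model of $\lambda_1$. Further multi-graftings turn it into a model $\sigma$ of $\lambda_2$ with long necks. By Lemma~\ref{l:carry} and Proposition~\ref{p:common}, $\sigma$ and $\sigma_2$ have a common multi-grafting.\qed

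\end{document}
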